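# Constant Price of Anarchy without Independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simple combinatorial auctions have constant price of anarchy when valuations are independent. When valuations are correlated, every sealed-bid auction with polynomial-length bids can lose a polynomial factor. We show that a little interaction replaces independence. We give a prior-free auction in which each bidder sends one polynomial-length message. For subadditive bidders with arbitrarily correlated valuations and signals, every Bayes–Nash equilibrium obtains a $1/10-\varepsilon$ fraction of the optimal welfare. The same auction turns per-bidder smoothness proofs for first-price item bidding into guarantees for correlated types. For XOS bidders we obtain $1/2-\varepsilon$ with logarithmically many rounds of simultaneous bids, which is nearly the fewest rounds possible.

## 1. Introduction

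Syrgkanis [S12] and Roughgarden [R12] showed that smoothness bounds on the price of anarchy extend to Bayesian games with independent types. The main auction application in [S12] is that simultaneous first-price auctions obtain a $1-1/e$ fraction of the optimal welfare for XOS (fractionally subadditive) bidders. That paper asks whether independence can be relaxed.

For those auctions it cannot [BR11, FFGL13]. This leaves the underlying design question:

> Is there a combinatorial auction with polynomial communication whose equilibria are all approximately efficient, however the bidders' valuations and information are correlated?

We answer yes, for all subadditive valuations.

### Previous results

Let $m$ be the number of items.

* **Independent types.** Simultaneous first-price auctions have price of anarchy at most $e/(e-1)$ for XOS bidders [S12], $2$ for subadditive bidders [FFGL13], and $O(k)$ for MPH-$k$ bidders [F+15].
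* **Correlated types, sealed bids.** Every simultaneous protocol with polynomial communication loses a factor $m^{\Omega(1)}$ for XOS bidders, even if they are obedient [DNO14, A17].
* **Correlated types, whole valuations as bids.** Constant bounds are known for XOS bidders when a bid is an entire valuation fixed in advance [BLNP14, DKT15]. Such a bid can have exponential size. If it is instead elicited by queries, bidders can react to the queries, and these analyses do not cover all the resulting equilibria.
* **Truthful mechanisms.** Their guarantees hold under any correlation. With polynomial communication, the best ratios I know are $O(\log\log m)$ for XOS bidders, due to Rubinstein and Singla [RS26], and $O((\log\log m)^3)$ for subadditive bidders, due to Assadi, Kesselheim and Singla [AKS21].

To my knowledge, no polynomial-communication auction was known to have constant price of anarchy under correlated types, even for XOS bidders.

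### New results

Assume that every nonzero value lies in $[1,H]$. Our auctions depend only on $m$, $H$ and $\varepsilon$. The auctioneer runs in polynomial time and never runs a deficit, and any bidder can abstain at no cost. We use no equilibrium refinement and no assumption against overbidding.

Say that an auction **guarantees $\alpha$** if, for every joint distribution of valuations and private signals, every Bayes–Nash equilibrium has expected welfare at least $\alpha\,\mathbb E[\mathrm{OPT}]$.

**Theorem 1 (main theorem).** For every $\varepsilon\in(0,1)$ there is an auction, the *dividend auction*, that guarantees $1/10-\varepsilon$ for subadditive bidders. The bidders act once each, in any fixed order. Each sees $m$ public numbers and sends $O(m^3\varepsilon^{-2}\log^2(2mH/\varepsilon))$ bits.

The bounds of [S12, FFGL13] rest on the following per-bidder property. For $0<\lambda\le 1\le\mu$, call a valuation $v$ *first-price $(\lambda,\mu)$-smooth* if, for every bundle $S$ and every finitely supported random price vector $P\ge0$, some bid vector $b\geq 0$ satisfies

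$$
\mathbb E\Big[v(X)-\sum_{j\in X}b_j\Big]\ \ge\ \lambda v(S)-\mu\sum_{j\in S}\mathbb E P_j,
\qquad X=\{j\in S:b_j\ge P_j\}. \tag{1}
$$

**Theorem 2 (extension to correlated types).** The same auction guarantees $\lambda^2/(20\mu)-\varepsilon$ whenever all valuations are first-price $(\lambda,\mu)$-smooth. For MPH-$k$ valuations it guarantees $1/(20k)-\varepsilon$.

**Theorem 3 (XOS bidders and few rounds).** Suppose the valuations are XOS with integer clauses.

(a) An auction in which each bidder, in turn, sends one number per item guarantees $1/2$.

(b) An auction with $O(\varepsilon^{-2}\log(2mH))$ rounds of simultaneous polynomial-length bids guarantees $1/2-\varepsilon$.

By a theorem of Assadi [A17], any constant guarantee needs $\Omega(\log m/\log\log m)$ rounds, already for $H=m$. So for polynomially bounded values, the number of rounds in (b) is optimal up to a factor $O(\log\log m)$.

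These auctions are not truthful, and the existence of a constant-factor truthful mechanism is not settled here. An individual bidder may receive a net payment. The deviations used for Theorems 1 and 2 have polynomial length, but I do not claim that they can be found in polynomial time.

### Ideas and credit

Interaction lets a bidder learn which items are cheap, but it also allows threats. In a first-price auction with sequential public bids, a worthless second bidder can threaten to outbid any positive bid. The first bidder then stays out, and the threat is never tested.

We make later competition pay earlier bidders. Each bidder can then secure a good utility at the prices she sees, whatever happens afterwards. For XOS bidders, additive supporting prices say how much compensation each item needs. Subadditive valuations have no such prices: losing one item can destroy half the value of a large bundle.

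Feldman, Fu, Gravin and Lucier [FFGL13] handle subadditivity by bidding an independent copy of the competing bids. Chawla and Dang [CD26] combine this with minimax to get one random bid whose loss is at most linear in the competing bids. Compensating that loss directly would owe each earlier bidder a fixed fraction of every later bid, which is unaffordable with many bidders. Our main step, Lemma 5, is a quadratic version in which a bidder needs compensation only in proportion to her own stake. Pro-rata dividends can pay for this.

The payment rule resembles a dynamic pari-mutuel market [P04]. The XOS auction adds a premium to the greedy algorithm of [DNS05]. Payments to displaced bidders appear in other settings in [GO04, CFMP09].

## 2. Preliminaries

There are $n$ risk-neutral bidders with quasilinear utilities, and a set $M$ of $m$ items. Valuations are monotone, with $v(\emptyset)=0$ and all nonzero values in $[1,H]$, where $H$ is an integer. For a vector $x$ we write $x(S)=\sum_{j\in S}x_j$. Vector inequalities are coordinatewise, and $\|\cdot\|$ is the Euclidean norm.

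A valuation is:

* *subadditive* if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$;
* *XOS* if it is a maximum of nonnegative additive functions, called clauses;
* *MPH-$k$* if it is a maximum of functions $S\mapsto\sum_{E\subseteq S,\,|E|\le k}h_E$ with all $h_E\ge0$.

Each bidder has a private signal that determines her own valuation. The joint distribution of signals is arbitrary. Our auctions are finite games, so equilibria exist whenever there are finitely many signals.

A *plan* for a bidder maps what she observes during the auction to a message. Below, utilities $u_i$ and revenue $\mathrm{Rev}$ are expectations over the coins of the auction and of any randomized plan.

Call an auction **privately $\alpha$-smooth** if each valuation $v_i$ has a possibly randomized plan $\mathrm{safe}(v_i)$ such that, for every valuation profile $v$ and every profile $\phi$ of deterministic plans,

$$
\sum_i u_i\big(\mathrm{safe}(v_i),\phi_{-i}\big)+\mathrm{Rev}(\phi)\ \ge\ \alpha\,\mathrm{OPT}(v). \tag{2}
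$$

This is smoothness with private deviations [LP11, RST17], applied to plans. The plans $\phi_{-i}$ may react to the deviation.

**A privately $\alpha$-smooth auction guarantees $\alpha$.** To see this, average (2) over the joint distribution of $(v,\phi)$ in an equilibrium. Bidder $i$ could always play $\mathrm{safe}(v_i)$, so her equilibrium utility is at least the expectation of the $i$th summand. Welfare is total utility plus revenue, which gives the claim.

The same argument covers coarse correlated equilibria. It also covers repeated play with arbitrarily changing valuations, up to the bidders' total regret against always playing safe.

Throughout, $(O_1,\dots,O_n)$ is an optimal allocation for the profile $v$.

## 3. Warm-up: XOS bidders

**The premium auction.** Each item has a public standing price $z_j$, initially $0$. Each bidder in turn submits $b\in\{0,\dots,H\}^M$. For every item with $b_j>z_j$, she becomes its holder and receives a premium $(b_j-z_j)/2$, and the standing price becomes $b_j$. At the end, each holder receives her items and pays their standing prices. Premiums are never returned.

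**Proof of Theorem 3(a).** The premiums telescope, so the revenue is $z^{\rm fin}(M)/2$, where $z^{\rm fin}$ is the final price vector.

Call $b$ *safe* for $v_i$ if $b(X)\le v_i(X)$ for all $X$. Define

$$
g(b,z)=\sum_j(b_j-z_j)^+,\qquad G_i(z)=\max_{b\text{ safe}}g(b,z).
$$

A safe bid placed at prices $z$ gives utility at least $g(b,z)/2$, whichever items the bidder ends up holding. Every clause of $v_i$ is safe. Taking a clause that attains $v_i(O_i)$ gives

$$
G_i(z)\ge v_i(O_i)-z(O_i). \tag{3}
$$

Let $\mathrm{safe}(v_i)$ submit a safe bid attaining $G_i(z)$. The prices $z$ that bidder $i$ sees do not depend on her own plan. They are therefore at most the final prices $z^{\rm fin}$ under $\phi$, and

$$
u_i(\mathrm{safe}(v_i),\phi_{-i})\ge\tfrac12\big(v_i(O_i)-z^{\rm fin}(O_i)\big).
$$

Summing over $i$ and adding the revenue proves (2) with $\alpha=1/2$. ∎

Integrality is only a convenience. For real clauses, measure money in units of $\varepsilon/m$ and round the clauses down. Rounded clauses remain safe, and every bundle keeps at least a $1-\varepsilon$ fraction of its value.

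## 4. The dividend auction

### 4.1 Rules

Set $\eta=\varepsilon/4$ and

$$
L=\lceil 20mH/\eta\rceil,\qquad N=L^2,\qquad \delta=20H/N,
$$

$$
J=\lceil 2m\ln(N+1)/\eta^2\rceil,\qquad K=(m+1)J+1,\qquad D=\lceil 201\,mHNK/\eta\rceil .
$$

These parameters serve only to make the game finite and the messages short.

Let $\mathcal P=\{0,\dots,N\}^M$ be the set of *score vectors*. A **bid** is a probability distribution on $\mathcal P$ with at most $K$ support points, whose probabilities are multiples of $1/D$. Its mean is the bidder's **stake**. A bid takes $O(K(m\log N+\log D))$ bits, which is the bound in Theorem 1.

1. Start with $W^0=0$. For $i=1,\dots,n$, bidder $i$ sees $W^{i-1}$ and submits a bid $\sigma_i$ with stake $w_i$. Set $W^i=W^{i-1}+w_i$.
2. After all bids are in, draw score vectors $s_i\sim\sigma_i$ independently. Each item goes to the bidder with the highest positive score on it, if there is one. Ties are broken by index.
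3. Bidder $i$ pays

$$
\pi_i=\underbrace{2\delta\big(\|W^i\|^2-\|W^{i-1}\|^2\big)}_{\text{cost of the stake}}\;-\;\underbrace{\delta\langle w_i,W^n\rangle}_{\text{dividend}} .
$$

The zero bid costs nothing. Summing the payments gives

$$
\mathrm{Rev}=\delta\|W^n\|^2\ \ge 0. \tag{4}
$$

We will see that $\delta(W^{i-1}_j)^2$ acts as a posted price for item $j$.

### 4.2 The property of valuations that we use

Let $0<\rho\le1$. Call $v$ **$\rho$-matching** if the following holds. For every bundle $S$ and every random $P\in\mathcal P$, there is a random $r\in\mathcal P$, independent of $P$ and zero outside $S$, such that

$$
\mathbb E r\le\mathbb E P
\qquad\text{and}\qquad
\mathbb E\,v(\{j\in S:r_j\ge P_j\})\ge\rho\,v(S).
$$

**Lemma 4 (the argument of [FFGL13]).** Subadditive valuations are $1/2$-matching.

*Proof.* Let $r$ be an independent copy of $P$, set to zero outside $S$. The sets $\{j\in S:r_j\ge P_j\}$ and $\{j\in S:P_j\ge r_j\}$ have the same distribution, and their union is $S$. By subadditivity, each has expected value at least $v(S)/2$. ∎

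### 4.3 One bid that withstands all competition

For a distribution $\sigma$ on $\mathcal P$ with mean $w$, and for $P\in\mathcal P$, define

$$
F(\sigma,P)=\mathbb E_{s\sim\sigma}\,v(\{j:s_j>P_j\})+\delta\langle w,\;P-5w\rangle .
$$

Let $\Delta_S$ be the set of all distributions on score vectors that are zero outside $S$.

**Lemma 5.** If $v$ is $\rho$-matching, then for every $S$ there is $\sigma^*\in\Delta_S$ such that

$$
F(\sigma^*,P)\ge\frac\rho5\,v(S)-2\eta\qquad\text{for all }P\in\mathcal P .
$$

*Proof.* Let $\tau$ range over distributions on $\mathcal P$. The function $(\sigma,\tau)\mapsto\mathbb E_{P\sim\tau}F(\sigma,P)$ is continuous on a product of simplices and linear in $\tau$. It is concave in $\sigma$, because its only nonlinear term is $-5\delta\|w\|^2$. By the minimax theorem, it suffices to find for each $\tau$ some $\sigma\in\Delta_S$ that meets the bound in expectation over $P\sim\tau$.

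Fix $\tau$ and write $p=\mathbb E P$.

*Case 1: $p_j\ge L$ for some $j\in S$.* Put score $N$ on $j$ with probability $p_j/(10N)$, and let all scores be zero otherwise. Then $w_j=p_j/10$ and all other stakes vanish. Hence

$$
\mathbb E F\ \ge\ \delta p_j^2/20\ \ge\ \delta L^2/20\ =\ H\ \ge\ v(S).
$$

*Case 2: $p_j<L$ for all $j\in S$.* Take $r$ from the matching property. With probability $1/5$, use the scores $s_j=\min(r_j+1,N)$ on $S$ and zero elsewhere. Otherwise use $s=0$.

For $j\in S$ we have $5w_j\le p_j+1$, and in particular $w_j\le L$. Thus

$$
\delta\langle w,p-5w\rangle\ \ge\ -\delta mL\ =\ -20mH/L\ \ge\ -\eta .
$$

By Markov's inequality, the event that $P_j=N$ for some $j\in S$ has probability at most $mL/N=m/L$. Outside this event, $r_j\ge P_j$ implies $\min(r_j+1,N)>P_j$ for every $j\in S$. So the first term of $F$ has expectation at least

$$
\tfrac15\big(\rho v(S)-Hm/L\big)\ \ge\ \tfrac\rho5v(S)-\eta .
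$$

Adding the two bounds completes the proof. ∎

The distribution $\sigma^*$ may have exponential support. We compress it while keeping its stake exactly, and then round the probabilities.

**Lemma 6.** If $v$ is $\rho$-matching, then for every $S$ there is a legal bid $\sigma_S\in\Delta_S$ such that

$$
F(\sigma_S,P)\ge(\rho/5-\varepsilon)\,v(S)\qquad\text{for all }P\in\mathcal P .
$$

*Proof.* If $v(S)=0$, use the zero bid. Otherwise $v(S)\ge1$. Let $\sigma^*$ be given by Lemma 5, and let $w$ be its mean. For $\sigma\in\Delta_S$ put

$$
f_\sigma(P)=\frac{\mathbb E_{s\sim\sigma}\,v(\{j:s_j>P_j\})}{v(S)}\in[0,1].
$$

*Reducing the support.* Given a distribution $\tau$ on $\mathcal P$, maximize $\mathbb E_\tau f_\sigma$ over all $\sigma\in\Delta_S$ with mean $w$. This is a bounded linear program in nonnegative variables with $m+1$ equality constraints, and $\sigma^*$ is feasible. So it has an optimal solution $\sigma[\tau]$ with at most $m+1$ support points, and $\mathbb E_\tau f_{\sigma[\tau]}\ge\mathbb E_\tau f_{\sigma^*}$.

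We use the standard guarantee for exponential weights [CL06, Theorem 2.2]: with $Q$ experts, $J$ steps and losses in $[-1,1]$, the regret is at most $\sqrt{2J\ln Q}$. Let the experts be the vectors $P\in\mathcal P$. When the algorithm plays $\tau_t$, give expert $P$ the loss $f_{\sigma[\tau_t]}(P)-f_{\sigma^*}(P)$. The algorithm's loss is then nonnegative at every step. Therefore $\bar\sigma=\frac1J\sum_t\sigma[\tau_t]$ satisfies

$$
f_{\bar\sigma}(P)-f_{\sigma^*}(P)\ \ge\ -\sqrt{2m\ln(N+1)/J}\ \ge\ -\eta
\qquad\text{for every }P .
$$

The distribution $\bar\sigma$ has at most $K-1$ support points and mean exactly $w$. Hence $F(\bar\sigma,P)\ge F(\sigma^*,P)-\eta v(S)$.

*Rounding.* Round each probability of $\bar\sigma$ down to a multiple of $1/D$, and move the removed mass to the zero vector. The result $\sigma_S$ is a legal bid.

At most $K/D$ mass moves. So the first term of $F$ changes by at most $HK/D$, and each coordinate of the stake changes by at most $NK/D$. The function $x\mapsto x(P_j-5x)$ is $10N$-Lipschitz on $[0,N]$. Thus $F$ changes by at most

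$$
(H+10\delta mN^2)\,K/D\ \le\ 201\,mHNK/D\ \le\ \eta .
$$

The total loss from $\rho v(S)/5$ is at most $3\eta+\eta v(S)\le\varepsilon v(S)$. ∎

### 4.4 The welfare guarantee

**Proposition 7.** If all valuations are $\rho$-matching, the dividend auction is privately $\alpha$-smooth with $\alpha=\rho/5-\varepsilon$.

*Proof.* Suppose bidder $i$ sees $A=W^{i-1}$ and submits the bid $\sigma_S$ that Lemma 6 gives for $v_i$. Let $w$ be its stake. We claim that, **whatever the other bids are**,

$$
u_i\ \ge\ \alpha\,v_i(S)-\delta\sum_{j\in S}A_j^2 . \tag{5}
$$

Fix the other bids, including those made in response to hers. Let $B=\sum_{k\ne i}w_k$, so that $W^n=w+B$. Her payment satisfies

$$
\frac{\pi_i}{\delta}
=4\langle A,w\rangle+\|w\|^2-\langle w,B\rangle
\ \le\ \sum_{j\in S}A_j^2+5\|w\|^2-\langle w,B\rangle .
$$

The inequality uses $4A_jw_j\le A_j^2+4w_j^2$ for $j\in S$, and $w_j=0$ for $j\notin S$.

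Let $P_j=\max_{k\ne i}s_{kj}$, with $P=0$ if there is no other bidder. Scores are drawn after all bids are fixed, so $P$ is independent of $s_i$. A maximum of nonnegative numbers is at most their sum, so $\mathbb E P\le B$. Bidder $i$ wins every item with $s_{ij}>P_j$. Hence

$$
\begin{aligned}
u_i
&\ge\mathbb E\,v_i(\{j:s_{ij}>P_j\})+\delta\langle w,\mathbb E P-5w\rangle-\delta\sum_{j\in S}A_j^2\\
&=\mathbb E_P\,F(\sigma_S,P)-\delta\sum_{j\in S}A_j^2 .
\end{aligned}
$$

Lemma 6 now gives (5).

Define $\mathrm{safe}(v_i)$ as follows: on seeing $A$, choose $S$ to maximize the right side of (5), and submit $\sigma_S$. This plan depends only on $v_i$.

Fix a profile of plans $\phi$, and let $W^0,\dots,W^n$ be the stake totals under $\phi$. If only bidder $i$ changes her plan, she still sees $W^{i-1}$, and $0\le W^{i-1}\le W^n$. Since $O_i$ is one candidate for $S$,

$$
u_i(\mathrm{safe}(v_i),\phi_{-i})\ \ge\ \alpha\,v_i(O_i)-\delta\sum_{j\in O_i}(W^n_j)^2 .
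$$

The bundles $O_i$ are disjoint, so the subtracted terms sum to at most $\delta\|W^n\|^2$. By (4), this is $\mathrm{Rev}(\phi)$, which proves (2). ∎

**Proof of Theorem 1.** Combine Lemma 4 and Proposition 7. ∎

## 5. The extension theorem

Theorem 2 follows from Proposition 7 and the next two lemmas.

**Lemma 8.** A first-price $(\lambda,\mu)$-smooth valuation is $\lambda^2/(4\mu)$-matching.

*Proof.* Fix $S$ and a random $P\in\mathcal P$ with mean $p$. Let $\theta=\lambda/2$. Let $\mathcal P_S$ be the set of score vectors that are zero outside $S$. For $r\in\mathcal P_S$ put

$$
f(r)=\mathbb E\,v(\{j\in S:r_j\ge P_j\}).
$$

Take any strictly positive $y\in\mathbb R^M$. Apply (1) to the random price vector that equals $0$ with probability $\theta$ and $(y_jP_j)_j$ otherwise. Let $b$ be the resulting bid.

Define $r\in\mathcal P_S$ by $r_j=\min(N,\lfloor b_j/y_j\rfloor)$ for $j\in S$. For $j\in S$, we have $b_j\ge y_jP_j$ exactly when $r_j\ge P_j$. Also $\langle y,r\rangle\le b(S)$.

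In the zero-price branch, the bidder wins $S$ and pays $b(S)$. Dropping her payment in the other branch, (1) gives

$$
\theta\big(v(S)-b(S)\big)+(1-\theta)f(r)\ \ge\ \lambda v(S)-\mu\langle y,p\rangle .
$$

It follows that

$$
\max_{r\in\mathcal P_S}\big[f(r)+\langle y,\mu p-\theta r\rangle\big]\ \ge\ \theta v(S). \tag{6}
$$

The left side is continuous in $y$, so (6) holds for all $y\ge0$.

Now maximize $\mathbb E f(r)$ over distributions on $\mathcal P_S$, subject to $\theta\,\mathbb E r\le\mu p$. This linear program is feasible, since $r=0$ is allowed. By duality, its value is the minimum over $y\ge0$ of the left side of (6). So its value is at least $\theta v(S)$.

Use an optimal distribution with probability $\theta/\mu$, and $r=0$ otherwise. Then $\mathbb E r\le p$ and $\mathbb E f(r)\ge\theta^2v(S)/\mu$. ∎

**Lemma 9.** MPH-$k$ valuations are $1/(4k)$-matching.

*Proof.* Fix $S$ and a random $P\in\mathcal P$ with mean $p$. Choose weights $h_E$ from the representation of $v$ that attain $v(S)$. Put $\hat r_j=\min(N,\lfloor2kp_j\rfloor)$ on $S$, and zero elsewhere.

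For $j\in S$, Markov's inequality gives $\Pr[P_j>\hat r_j]\le1/(2k)$. So each $E\subseteq S$ with $|E|\le k$ lies inside $\{j\in S:\hat r_j\ge P_j\}$ with probability at least $1/2$. This set therefore has expected value at least $v(S)/2$.

Use $r=\hat r$ with probability $1/(2k)$, and $r=0$ otherwise. Then $\mathbb E r\le p$, and the expected value is at least $v(S)/(4k)$. ∎

## 6. Logarithmically many rounds

We return to XOS valuations with integer clauses and the notation of Section 3. For $\varepsilon\in(0,1)$, let

$$
T=\lceil4\varepsilon^{-2}\ln(2mH)\rceil,\qquad
\mathcal U=\{\lceil(1+\varepsilon)^k\rceil:k=0,1,2,\dots\}\cap[1,H].
$$

**The premium auction in rounds.** Each bidder is privately assigned an independent uniform round in $\{1,\dots,T\}$. At the start of a round, the standing prices are announced. The bidders assigned to it simultaneously submit lists of at most $|\mathcal U|$ bid vectors.

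The auctioneer processes these bidders in index order. From each nonempty list he executes a vector maximizing $g(b,z)$ at the current prices $z$. Premiums, allocation and final payments are as in Section 3.

The difficulty is that prices can rise between the announcement and the execution of a bid. The next lemma shows that this cannot hurt a bidder in many rounds.

**Lemma 10.** For each valuation $v_i$ there is a randomized rule that maps prices $x$ to a list $\mathcal L(x)$ of at most $|\mathcal U|$ safe bids, with the following property. For every fixed chain of integer price vectors $0\le x_1\le y_1\le x_2\le\dots\le x_T\le y_T$ and every integer $V\ge0$,

$$
\frac1T\sum_t\mathbb E\max_{b\in\mathcal L(x_t)}g(b,y_t)
\ \ge\ \frac1T\sum_t\min\{V,G_i(y_t)\}-2\varepsilon V .
$$

Here the maximum over an empty list is $0$.

*Proof.* An *atom* is a pair $(j,\ell)\in M\times\{1,\dots,H\}$. It is *alive* at prices $z$ if $\ell>z_j$. A bid $b$ *covers* it if $\ell\le b_j$. Thus $g(b,z)$ counts the alive atoms that $b$ covers. Note that $G_i(z)\le H$.

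For an integer $1\le U\le G_i(z)$, consider the sets of exactly $U$ atoms that are alive at $z$ and covered by a single safe bid. Let $Q_U(z)$ be the convex hull of their indicator vectors. Define

$$
h(q)=\sum_e q_e\ln(1/q_e),\qquad \Phi_U(z)=\max_{q\in Q_U(z)}h(q).
$$

Then $0\le\Phi_U(z)\le U\ln(mH)$. As $z$ increases, $Q_U(z)$ shrinks, so $\Phi_U(z)$ does not increase.

The list $\mathcal L(x)$ has one bid $b^U$ for each $U\in\mathcal U$ with $U\le G_i(x)$. To obtain it, let $q$ maximize $h$ on $Q_U(x)$. Draw one of the sets above at random so that its indicator has mean $q$, and let $b^U$ be a safe bid covering it.

We claim that if $y\ge x$ and $G_i(y)\ge U$, then

$$
\mathbb E\,g(b^U,y)\ \ge\ U-\big(\Phi_U(x)-\Phi_U(y)\big). \tag{7}
$$

Let $q'$ maximize $h$ on $Q_U(y)\subseteq Q_U(x)$. The derivative of $h$ at $q$ in the direction $q'-q$ is nonpositive. This forces $\operatorname{supp}q'\subseteq\operatorname{supp}q$, since otherwise the derivative is $+\infty$. Both vectors have total mass $U$, so it also gives $\sum_e q'_e\ln(1/q_e)\le h(q)$.

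Using $a\ln(a/c)\ge a-c$, we obtain

$$
h(q)-h(q')\ \ge\sum_{e\in\operatorname{supp}q'}q'_e\ln\frac{q'_e}{q_e}\ \ge\ U-\sum_{e\in\operatorname{supp}q'}q_e .
$$

Every atom in $\operatorname{supp}q'$ is alive at $y$. So the last sum is at most $\mathbb E\,g(b^U,y)$, which proves (7).

Now put $R_t=\min\{V,G_i(y_t)\}$. For each $t$ with $R_t\ge1$, choose $U_t\in\mathcal U$ with $R_t/(1+\varepsilon)\le U_t\le R_t$. Then $U_t\ge R_t-\varepsilon V$. Apply (7) to $x_t$, $y_t$ and $U_t$.

For a fixed $U$, the drops $\Phi_U(x_t)-\Phi_U(y_t)$ over the rounds with $U_t=U$ sum to at most $U\ln(mH)$, because $\Phi_U$ is monotone along the chain. All the drops together are therefore at most

$$
\ln(mH)\sum_{U\in\mathcal U,\ U\le V}U\ \le\ \frac{4V}{\varepsilon}\ln(mH)\ \le\ \varepsilon VT .
$$

Summing over $t$ and dividing by $T$ proves the lemma. ∎

**Proof of Theorem 3(b).** Let $\mathrm{safe}(v_i)$ submit $\mathcal L(x)$ at announced prices $x$. Fix $v$, the plans $\phi$, and a bidder $i$. Condition on the rounds assigned to all other bidders.

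Consider the run in which $i$ is never processed. Let $x_t$ be its prices at the start of round $t$. Let $y_t$ be its prices when $i$'s position in the index order is reached in round $t$. These vectors form a fixed chain as in Lemma 10.

If $i$ is assigned round $t$, then she sees $x_t$ and her list is processed at $y_t$, whatever her plan. Her round $t_i$ is uniform.

Apply Lemma 10 with $V=v_i(O_i)$. By (3), $\min\{V,G_i(y_t)\}\ge V-y_t(O_i)$. In the actual run under $\phi$, the final prices satisfy $z^{\rm fin}\ge y_{t_i}$. Removing the conditioning gives

$$
u_i(\mathrm{safe}(v_i),\phi_{-i})\ \ge\ \tfrac12\Big((1-2\varepsilon)\,v_i(O_i)-\mathbb E\,z^{\rm fin}(O_i)\Big).
$$

Summing over $i$ and adding $\mathrm{Rev}(\phi)=\frac12\mathbb E\,z^{\rm fin}(M)$ proves (2) with $\alpha=1/2-\varepsilon$. ∎

**Nearly this many rounds are necessary.** Assadi [A17] proves that every randomized $r$-round blackboard protocol with polynomial communication has approximation ratio $\Omega(m^{1/\Theta(r)}/r)$ for XOS bidders. His instances have $0/1$ clauses, so $H\le m$.

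Suppose an $r$-round auction with polynomial-length messages guarantees $\alpha$ on these instances. For each prior over them, an equilibrium gives an $r$-round protocol with $\mathbb E[\text{welfare}-\alpha\,\mathrm{OPT}]\ge0$. For fixed $m$ and $n$ there are finitely many instances and deterministic protocols of this size. By minimax, one randomized protocol then achieves $\alpha\,\mathrm{OPT}$ in expectation on every instance. So constant $\alpha$ requires $r=\Omega(\log m/\log\log m)$.

Whether polylogarithmically many rounds suffice for a constant guarantee with all subadditive bidders remains open.
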